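\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb{R})}
\newcommand{\MD}{\mathcal{MD}(k,\lambda)}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{question}{Question}

\title[A dimension gap for dilation surfaces]{Teichm\"uller dynamics and a dimension gap for dilation surfaces and piecewise affine circle homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
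We study the set of directions in which the foliation of a dilation surface fails to be Morse-Smale. We prove that its box dimension is less than $1$ on every dilation surface, of any genus, which has a singularity with non-trivial dilation factor. It follows that for every piecewise affine circle homeomorphism $f$ other than a rotation, the parameters $t$ for which $f+t$ has irrational rotation number form a set of Hausdorff dimension strictly between $0$ and $1$. We also answer a question of Ghazouani on the dimension of the set of minimal foliations in the moduli space of dilation tori.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the size of the set of parameters which are not Morse-Smale in families of piecewise affine circle homeomorphisms and of transversally affine foliations on surfaces.

\vspace{3mm}

\noindent One can ask three increasingly precise questions about such a set:
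\begin{itemize}
\item is it nowhere dense?
\item does it have Lebesgue measure zero?
\item is its dimension smaller than that of the family?
\end{itemize}

\noindent The first one goes back to Peixoto \cite{Peixoto} for smooth flows on surfaces, and was treated by Liousse \cite{Liousse} in the space of transversally affine foliations. The second one has a negative answer for smooth circle diffeomorphisms, by the work of Arnold \cite{Arnold} and Herman \cite{Herman}. Singularities change the picture. Irrational rotation numbers occur with measure zero in families of critical circle maps (\'Swi\k{a}tek \cite{Swiatek}) and of maps with one break point (Khanin and Vul \cite{KV}). For critical circle maps, Graczyk and \'Swi\k{a}tek \cite{GS} went on to prove that the Hausdorff dimension of these parameters lies in $[\frac13,1)$. In the piecewise affine case our starting point is the following result.

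\begin{theorem}[Ghazouani, \cite{Gh}]
\label{source}
Among piecewise affine circle homeomorphisms with two break points, those which are Morse-Smale have full Lebesgue measure.
\end{theorem}

\noindent We answer the third question for any number of break points, and in each individual family $f+t$.

\begin{theorem}
\label{circle}
Let $f$ be an orientation-preserving piecewise affine homeomorphism of $\R/\Z$ which is not a rotation. There is $\epsilon>0$, depending only on the jumps of $\log Df$, such that
\begin{enumerate}
\item the set of $t\in\R/\Z$ for which $f+t$ is not Morse-Smale has upper box dimension at most $1-\epsilon$;
\item the set of $t$ for which $f+t$ has irrational rotation number has Hausdorff dimension at least $\epsilon$.
\end{enumerate}
\end{theorem}

\noindent The first point is the genus one case of a theorem on \textit{dilation surfaces}, the surfaces obtained from polygons by identifying parallel sides with maps $\zeta\mapsto a\zeta+b$, $a>0$. A singular point $v$ of such a surface has an angle $2\pi k_v$ and a dilation factor $\lambda_v>0$. We call the surface \textit{dissipative} if $\lambda_v\neq1$ for at least one $v$. Our main theorem is the following.

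\begin{theorem}
\label{main}
On every dissipative dilation surface, the directional foliation is Morse-Smale outside a closed set of directions of upper box dimension at most $1-\epsilon$, for some $\epsilon>0$. For triangulable surfaces, $\epsilon$ depends only on the angles and the dilation factors of the singular points.
\end{theorem}

\noindent The estimate is uniform enough to be integrated over the moduli space $\MD$ of triangulable surfaces with given angles and factors.

\begin{theorem}
\label{moduli}
Assume that some $\lambda_v$ differs from $1$. The surfaces in $\MD$ whose vertical foliation is not Morse-Smale form a set of Hausdorff dimension less than $d=\dim\MD$. In genus one, those whose vertical foliation is minimal form a set of Hausdorff dimension strictly between $d-1$ and $d$.
\end{theorem}

\noindent For tori with two singularities $d=5$, and Theorem \ref{moduli} answers both parts of Question 5 of \cite{Gh}. For dissipative surfaces, Theorem \ref{main} is a quantitative answer to Question 3 of that article (do Morse-Smale directions have full measure?), and it answers Question 4 (is there a dilation cylinder?). Almost every surface with at least two singular points is dissipative. Surfaces all of whose factors equal $1$ are not covered, and for them we only obtain a recurrence statement, Theorem \ref{recurrence}.

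In higher genus, the closest earlier results are the following. Particular surfaces of genus two are analysed in \cite{BFG,BS}. Tahar \cite{Tahar} proves that Morse-Smale directions contain an open dense set when the surface has a horizon saddle connection. Boulanger, Ghazouani and Tahar \cite{BGT} prove that on every dilation surface the directions of closed geodesics, flat or hyperbolic, are dense.

\vspace{2mm}

\noindent In \cite{Gh}, moduli spaces of dilation surfaces are compared with hyperbolic manifolds of infinite volume. In this analogy
\begin{itemize}
\item Theorem \ref{source} corresponds to Ahlfors' theorem \cite{Ahlfors} that the limit set of a geometrically finite Kleinian group of infinite covolume has area zero;
\item Theorem \ref{main} corresponds to the theorem of Sullivan \cite{Sullivan} and Tukia \cite{Tukia} that this limit set has dimension less than $2$.
\end{itemize}
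The proof of Theorem \ref{source} rests on an invariant volume and on the finiteness of the volume of the cusp. We use neither, and work inside one $\SL$-orbit at a time.

\vspace{3mm}

\paragraph*{\bf Outline of the article}
In Sections \ref{dilation} and \ref{action} we introduce a function $D$ which measures how degenerate a surface is, and the length $w_v$ of the shortest saddle connection at a singular point $v$. In Section \ref{energy} we show that, up to an error $O(D)$, a combination $\sum c_v\log w_v$ is subharmonic along $\SL$-orbits. The coefficient $c_v$ is positive exactly when $\lambda_v\ne1$.

\noindent We then argue by contradiction. In Section \ref{scales}, a set of exceptional directions of dimension close to $1$ is turned into almost invariant probability measures on the orbit. Section \ref{nondivergence} contains the main geometric step: $D$ remains bounded in probability for these measures. Finally, in Section \ref{dynamics} we show that $\log w_v$ then decreases linearly along the Teichm\"uller flow, which contradicts subharmonicity.

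\section{Dilation surfaces}
\label{dilation}

\begin{defi}
A dilation surface is a closed connected surface $X$, with a finite non-empty set $S$ of singular points and an atlas on $X\setminus S$ whose transition maps are of the form $\zeta\mapsto a\zeta+b$ with $a>0$, $b\in\C$. Each $v\in S$ is required to have a neighbourhood obtained from a sector of angle $2\pi k_v$, $k_v\in\Z_{>0}$, by gluing the point at distance $\varrho$ from the vertex on the first side to the point at distance $\lambda_v\varrho$ on the last side.
\end{defi}

\noindent One has $\prod\lambda_v=1$. Marked points, for which $k_v=\lambda_v=1$, are allowed. A \textit{saddle connection} is a straight segment which meets $S$ exactly at its two ends. We call \textit{slope} of a vector $x+iy$ the number $-x/y$, so that the vertical direction has slope $0$. We set
$$E(X)=\text{closure in }\mathbb{RP}^1\text{ of the set of slopes of saddle connections}.$$
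A directional foliation is \textit{Morse-Smale} if it has no saddle connection, has finitely many closed leaves, all attracting or repelling, and if every half-leaf which does not end in $S$ has a closed leaf as its limit set.

The surface is \textit{triangulable} if it has a triangulation by saddle connections. Every surface becomes triangulable after marking finitely many points (see \cite[Section 2]{BGT}), and a foliation which is Morse-Smale after marking was so before. \textbf{From now on all surfaces are triangulable.} We put $\Lambda=\max_v\max(\lambda_v,\lambda_v^{-1})$. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $(k,\lambda)=(k_v,\lambda_v)_{v\in S}$.

\subsection{Free convex sets}

We use the following theorem of Veech, whose proof can be found in the appendix of \cite{DFG}; see also \cite[Section 3]{Tahar}.

\begin{theorem}[Veech]
\label{veech}
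On a triangulable dilation surface, every affine immersion of an open disc extends continuously to the closed disc.
\end{theorem}

\noindent Given a germ of chart, we say that a convex subset of the plane is \textit{free} if the inverse of the chart continues to an immersion of this set into $X\setminus S$. Such a continuation is unique.

\begin{lemma}
\label{sweep}
Let $K\subset\C$ be a compact convex set with non-empty interior, containing $0$, such that every boundary point other than $0$ lies in a closed disc contained in $K$. Place $0$ at a regular point of $X$ or, if $0\in\partial K$, at a singular point (with a choice of sheet). Then either $RK\setminus\{0\}$ is free for all $R>0$, or there is a smallest $R$ for which it is not. For this $R$ the interior of $RK$ is free, the immersion extends continuously to $RK$, and some boundary point other than $0$ is sent to $S$.
\end{lemma}

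\begin{proof}
The values of $R$ for which $RK\setminus\{0\}$ is free form an open interval $(0,R_0)$. Suppose $R_0<\infty$. The interior of $R_0K$ is free. Let $b\neq0$ be a boundary point. By Theorem \ref{veech} the immersion has a limit at $b$ along an interior disc. Near $b$ it is therefore the inverse of a chart, regular or conical, at the limit point. If all these limits were regular, $R_0K\setminus\{0\}$ would be free.
\end{proof}

\subsection{The invariant $D$}

Let $v\in S$. Cut a neighbourhood of $v$ along a positive horizontal ray, and fix a chart on the resulting sector, sending $v$ to $0$, with arguments in $[0,2\pi k_v)$. Segments issued from $v$ are measured in this chart. Continuing the chart across the cut changes lengths by a factor at most $\Lambda$.

The horizontal rays divide the cone at $v$ into $2k_v$ open \textit{half-planes}. For a half-plane $\xi$ at $v$ and an open interval $J\subset\R$ we define
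\begin{itemize}
\item $w_v$, the infimum of the lengths of the saddle connections issued from $v$;
\item $\ell_\xi(J)\in[w_v,\infty]$, the same infimum over those which lie in $\xi$ and have slope in $J$, and $\ell_\xi=\ell_\xi((-1,1))$;
\item $R_v(\phi)$, the supremum of the radii of the free open discs having $v$ on their boundary and centred on the ray of argument $\phi$, and $W_v=\sup_\phi R_v(\phi)$.
\end{itemize}
By Lemma \ref{sweep}, applied to convex hulls of $0$ and a small disc, $\ell_\xi(J)$ is also the radius of the largest free open sector in $\xi$ with slopes $J$. We set
$$D(X)=1+\sum_{v\in S}\Big|\log\frac{W_v}{w_v}\Big|.$$
For a regular point $p$, let $r(p)$ be the radius of the largest free disc centred at $p$. It depends on a chart at $p$, and it is $1$-Lipschitz in each chart. We write $B_v(\varrho)$ for the union of the segments of length less than $\varrho$ issued from $v$.

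\begin{lemma}
\label{polar}
\begin{enumerate}
\item One has $0<w_v/2\Lambda\le R_v(\phi)\le W_v<\infty$, and $D$ remains bounded under small deformations of a triangulation.
\item Every regular point $p$ has polar coordinates $(v,\phi,\varrho)$ with $\varrho\le R_v(\phi)$ such that $r(p)=\varrho$ in the chart at $v$.
\item The neighbourhoods $B_v(w_v/2\Lambda)$ are embedded and disjoint, and on them $r$ is the distance to $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a triangulation whose angles are at most $\pi-2\beta$. A disc of radius $R$ through $v$ has a chord of length at least $2R\sin\beta$ along some edge issued from $v$. This bounds $W_v$ from above, and the altitudes of the triangles at $v$ bound $w_v$ from below. By Lemma \ref{sweep}, a maximal free disc through $v$ has a chord which is a saddle connection from $v$, so that $2R_v(\phi)\ge w_v/\Lambda$. This gives (1).

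The maximal free disc centred at $p$ is bounded, because $p$ is joined to a vertex of its triangle. It has a singular point on its boundary, which gives (2). If $\varrho<R_v(\phi)$, the disc of radius $\varrho$ centred at $(v,\phi,\varrho)$ has exactly one singular boundary point. The coordinates in (2) are then unique, and (3) follows.
\end{proof}

\subsection{Long sectors are trapped}

The next lemma is a quantitative relative of \cite[Lemma 3.3]{Tahar}.

\begin{lemma}
\label{trap}
Let $\xi$ be a half-plane at $v$. If $\ell_\xi>w_ve^{CD(X)}$, then every ray issued from $v$ in $\xi$ with slope in $[-\frac12,\frac12]$ avoids $S$ and converges to an attracting closed leaf.
\end{lemma}

\begin{proof}
Let $\varphi$ be the immersion of the sector with slopes $(-1,1)$ and radius $\ell_\xi$, and let $e$ be the unit vector of the ray. Put $p_m=10^mw_ve$, for those $m\ge0$ such that $2|p_m|<\ell_\xi$. The disc of radius $|p_m|/4$ around $p_m$ lies in the sector, so that in the chart of the sector
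$$|p_m|/4\le r(p_m)\le|p_m|.$$
Let $(v_m,\phi_m,\varrho_m)$ be polar coordinates of $\varphi(p_m)$ given by Lemma \ref{polar}(2). We claim that $\varrho_m\ge w_{v_m}/10\Lambda^2$. Otherwise the segment from $p_m$ back to $v$, whose length in the chart at $v_m$ is at most $4\varrho_m$, stays in $B_{v_m}(w_{v_m}/2\Lambda)$. It is then radial, so $v_m=v$ and $|p_m|=\varrho_m<w_v$, which is false.

Thus the triples $(v_m,\phi_m,\log\varrho_m)$ lie in a union of $O(D)$ squares of side $1/400$. If $C$ is large, two of them, with indices $m<n$, lie in the same square. The segment from $v_n=v_m$ to $\varphi(p_n)$ then lies in the maximal free disc centred at $\varphi(p_m)$, and $\varphi(p_n)=\varphi(p')$ for a point $p'$ with $|p'-p_m|\le|p_m|/100$. Hence there is a map $g(\zeta)=a\zeta+b$ with $g(p_n)=p'$ and $\varphi\circ g=\varphi$ near $p_n$. By convexity this identity holds wherever both sides are defined. Moreover
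$$a=\frac{r(p')}{r(p_n)}\le\frac{1.01\,|p_m|}{|p_n|/4}<\frac12.$$

Let $I$ be the segment perpendicular to $e$, centred at $p'$, of half-length $|p_m|/10$. Translate it in the direction $e$ until it contains $p_n$. It stays in the sector, and ends up within $0.11\,|p_m|$ of $p_n$. So $g$ maps this translate into $I$. The foliation therefore induces an affine contraction of $I$ into itself, along leaves which avoid $S$. Since the ray crosses $I$, the lemma follows.
\end{proof}

\begin{proposition}
\label{MS}
Every direction outside $E(X)$ is Morse-Smale.
\end{proposition}

\begin{proof}
After a linear change of the charts, the direction is vertical and $\ell_\xi=\infty$ for all $\xi$. By Lemma \ref{trap}, every separatrix, oriented away from its singular point, lies in the open basin of an attracting closed leaf. An infinite half-leaf which accumulates on $S$ accumulates on such a separatrix, and so it enters a basin. If it does not accumulate on $S$, its limit set is a closed leaf by Schwartz's theorem \cite{Schwartz}: for a $C^2$ flow on a closed orientable surface, a limit set without fixed points is a closed orbit or the whole surface.

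A closed leaf with trivial linear holonomy could be pushed sideways until it meets a vertex of the triangulation, and this would produce a vertical saddle connection. So all closed leaves are attracting or repelling. There are finitely many of them by \cite[Lemma 3.2]{Tahar}.
\end{proof}

\section{Moduli spaces and action of $\SL$}
\label{action}

The moduli space $\MD$ is an orbifold, locally parametrised by the shapes of the triangles of a triangulation. The group $\SL$ acts on it by post-composition of the charts, and this action is locally free; see \cite{Veech} and \cite[Section 3]{Gh}.

\subsection{The orbit of a surface}

For $z=\theta+i\eta$ in the upper half-plane $\Hy$, let $X_z$ be the surface obtained from $X$ by replacing each chart $x+iy$ with $x+zy$. We do the same with the charts fixed at the singular points. A direction of slope $\theta'$ on $X$ has slope $(\theta'-\theta)/\eta$ on $X_z$. The path $t\mapsto X_{\theta+ie^{-t}}$ is, up to a constant change of speed, an orbit of the Teichm\"uller flow.

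We give $\Hy$ the law of the affine group, $z\cdot g=\re z+(\im z)\,g$. The identity element is $i$, left translations are isometries of the hyperbolic distance $d$, and $(X_z)_g=X_{z\cdot g}$. The half-planes at the singular points do not depend on $z$. We write $w_v(z)$, $\ell_\xi(J,z)$, $D(z)$ for the quantities attached to $X_z$.

For each non-zero vector, $\log|x+zy|$ is a $1$-Lipschitz function of $z$, and it does not increase when $z$ moves vertically downwards. The same is true of $\log w_v(z)$, and of the logarithm of the infimum of the lengths of any fixed non-empty family of saddle connections issued from $v$. A disc of radius $R$ in $X_z$ is an ellipse in $X_{z'}$, and this ellipse contains a disc of radius $e^{-3d(z,z')}R$ tangent at any given boundary point. Hence
\begin{equation}
\label{lip}
|D(z)-D(z')|\le C\,(1+d(z,z')).
\end{equation}

\subsection{Dependence of $E(X)$ on the surface}

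\begin{lemma}
\label{stable}
The map $X\mapsto E(X)$ is locally Lipschitz for the Hausdorff distance on closed subsets of $\mathbb{RP}^1$.
\end{lemma}

\begin{proof}
Let $X$ and $X'$ be at distance $\delta$ in a small coordinate neighbourhood. The homeomorphism $X'\to X$ which is affine on each triangle changes directions by less than $L\delta$, where $L$ depends on the neighbourhood. It sends a saddle connection of $X'$ to a polygonal path of $X$ from $S$ to $S$, all of whose directions lie in the open interval $J$ of radius $L\delta$ around the original direction. If $J$ were disjoint from $E(X)$, the infinite sector with directions $J$ at the initial point would be free. The path would stay in this sector and could not end in $S$. So $J$ meets $E(X)$, and we conclude by symmetry.
\end{proof}

\section{Energy of the linear holonomy}
\label{energy}

Put
$$\kappa_v=\frac{\log\lambda_v}{2\pi},\qquad c_v=\frac{2\pi k_v\kappa_v^2}{k_v^2+\kappa_v^2}.$$
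Let $\sigma_T$ be the uniform probability measure on the hyperbolic circle of centre $i$ and radius $T$. This section is devoted to the following inequality.

\begin{proposition}
\label{mean}
For all $X\in\MD$, $z\in\Hy$ and $T>0$,
$$\sum_{v\in S}c_v\int\log\frac{w_v(z)}{w_v(z\cdot g)}\,d\sigma_T(g)\ \le\ C\,D(z)+C\int D(z\cdot g)\,d\sigma_T(g).$$
\end{proposition}

\noindent The linear holonomy of $X$ is a cohomology class on $X\setminus S$ with period $2\pi\kappa_v$ around $v$. Its Dirichlet energy is infinite when $X$ is dissipative, and we are going to estimate the finite part of this energy.

\subsection{The Hodge norm}

We recall a classical fact, whose role in Teichm\"uller dynamics is developed in \cite{Forni}. On a closed Riemann surface, the squared Hodge norm of a real cohomology class is the minimum of the energy $\int\beta\wedge*\beta$ over the closed square-integrable forms $\beta$ in the class. If $\Pi$ is the period matrix and $p,q$ are the vectors of $A$-periods and $B$-periods of the class, this minimum is
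$$(q-\Pi p)^*(\im\Pi)^{-1}(q-\Pi p)=\sup_{u}\ \big(2\re u^*(q-\Pi p)-u^*(\im\Pi)u\big),$$
where $u$ ranges over complex vectors. In a holomorphic family, and for a class with constant periods, this is a continuous supremum of harmonic functions. It is therefore subharmonic.

\subsection{Proof of Proposition \ref{mean}}

Fix a bounded hyperbolic disc $\mathcal B\subset\Hy$. It suffices to find a subharmonic function $\Phi$ on $\mathcal B$ such that
\begin{equation}
\label{phi}
\Big|\Phi(z)-\sum_vc_v\log w_v(z)\Big|\le C\,D(z),
\end{equation}
with $C$ independent of $\mathcal B$, and to apply the mean value inequality.

\vspace{2mm}
\noindent\textit{A holomorphic family.} Let $a_v=k_v-i\kappa_v$, and let $\zeta=x+zy$ be the chart of $X_z$ at $v$. One turn around $v$ adds $2\pi ia_v$ to $\log\zeta$. So $\tau_v=\exp(a_v^{-1}\log\zeta)$ is a holomorphic coordinate centred at $v$. The charts $(x+zy,z)$ and $(\tau_v,z)$ make $(X_z)_{z\in\Hy}$ a holomorphic family of closed Riemann surfaces. On the fundamental sector,
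$$\log|\tau_v|=\re(a_v^{-1})\log|\zeta|+O(1),\qquad\log|\zeta|=k_v\log|\tau_v|+\kappa_v\arg\tau_v.$$
Define $s_v=s_v(z)$ by $\log s_v=\re(a_v^{-1})\log w_v(z)-C$. For suitable constants, the disc $U_v=\{|\tau_v|<s_v\}$ satisfies $B_v(cw_v)\subset U_v\subset B_v(w_v/2\Lambda)$.

On the Riemann sphere, fix disjoint coordinate discs $\{|\tau_v'|<2\}$ indexed by $S$. Since $\sum\kappa_v=0$, we can fix a smooth closed form $\beta'$ on the complement of their centres which equals $-\kappa_v\,d\arg\tau_v'$ on each disc. Let $\delta>0$ be much smaller than all the $s_v(z)$, $z\in\mathcal B$. Remove the discs $\{|\tau_v|<\delta\}$ from $X_z$ and the discs $\{|\tau_v'|<1\}$ from the sphere, and glue by $\tau_v\tau_v'=\delta$. We obtain a holomorphic family $(Y_z)_{z\in\mathcal B}$ of closed Riemann surfaces.

\vspace{2mm}
\noindent\textit{A class with constant periods.} In each chart of $X_z$ define $u_z=\log r$ outside the discs $U_v$. On the annulus $\delta\le|\tau_v|\le s_v$, and in the chart at $v$, define
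$$u_z=\kappa_v\arg\tau_v+k_v\log s_v\,\frac{\log(|\tau_v|/\delta)}{\log(s_v/\delta)}.$$
By Lemma \ref{polar}(3) the two definitions agree on $\partial U_v$. A change of chart of ratio $a$ adds $\log a$ to $u_z$. Thus $du_z$ and $\beta'$ together define a closed form $\beta_z$ on $Y_z$. The ratios of the changes of charts do not depend on $z$, nor do the boundary values $\kappa_v\arg\tau_v$ of $u_z$ on the gluing circles. Consequently the periods of $\beta_z$ do not depend on $z$. The squared Hodge norm $\Psi(z)$ of its class is subharmonic on $\mathcal B$.

\vspace{2mm}
\noindent\textit{Estimates.} Any form in the class has period $2\pi\kappa_v$ around the annulus at $v$. By the Cauchy--Schwarz inequality,
$$\Psi(z)\ge\sum_v2\pi\kappa_v^2\log(s_v/\delta).$$
For the upper bound we compute the energy of $\beta_z$. On the sphere it is a constant. On the annulus at $v$ it is
$$2\pi\kappa_v^2\log(s_v/\delta)+\frac{2\pi(k_v\log s_v)^2}{\log(s_v/\delta)},$$
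and we choose $\delta$ so small that the second term is at most $1$ on $\mathcal B$. On the rest of $X_z$ we use that $r$ is $1$-Lipschitz, and the polar coordinates of Lemma \ref{polar}(2):
$$\int_{X_z\setminus\bigcup U_v}|\nabla\log r|^2\le\sum_v\int_0^{2\pi k_v}\!\!\int_{cw_v}^{W_v}\frac{d\varrho}{\varrho}\,d\phi\le C\,D(z).$$
Since $c_v=2\pi\kappa_v^2\re(a_v^{-1})$, the function $\Phi=\Psi+\sum_v2\pi\kappa_v^2\log\delta$ satisfies \eqref{phi}. \qed

\section{Typical scales of a large set of directions}
\label{scales}

In this section and the next one, no assumption is made on the dilation factors. We write $|A|$ for the Lebesgue measure of $A\subset\R$.

\begin{defi}
A critical sequence consists of surfaces $X_j\in\MD$, numbers $N_j\to\infty$ and measurable sets $A_j\subset[-1,1]$ such that
\begin{itemize}
\item $D(X_j)=o(N_j)$;
\item $\dist(\theta,E(X_j))\le e^{-N_j}$ for all $\theta\in A_j$;
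\item $|A_j|\ge e^{-o(N_j)}$.
\end{itemize}
\end{defi}

\noindent We fix such a sequence and usually omit the index $j$. Choose independently and uniformly $\theta\in A$, $t\in[0,N]$ and $u\in[-\frac12,\frac12]$, and put
$$\gamma(s)=\theta+ie^{-s},\qquad z=\gamma(t)+ue^{-t}.$$
Note that $d(z,\gamma(t))\le\frac12$. We are going to describe the random surface $X_z$ as $j\to\infty$.

\subsection{Almost invariance}

A measure of almost full dimension looks uniform at most scales. This principle is familiar from Furstenberg's study of magnifications of measures \cite{Furstenberg}, and we need it in the following form.

\begin{lemma}
\label{folner}
For each $g\in\Hy$, the total variation distance between the laws of $z$ and $z\cdot g$ tends to $0$.
\end{lemma}

\begin{proof}
For a probability density $\psi$ on $\R$, write $\psi_s(x)=e^s\psi(e^sx)$. Let $G$ be the standard Gaussian density, $f=\mathbf 1_A/|A|$ and $f^s=f*G_s$. The heat equation $\partial_sf^s=-e^{-2s}(f^s)''$ gives de Bruijn's identity (see \cite{Stam}), and with the Cauchy--Schwarz inequality we get
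$$\frac{d}{ds}\int f^s\log f^s=e^{-2s}\int\frac{((f^s)')^2}{f^s}\ge\big(e^{-s}\|(f^s)'\|_1\big)^2.$$
The integral $\int f^s\log f^s$ is at most $\log(1/|A|)$. At $s=0$ it is bounded below, because $f^0$ has variance at most $2$. Hence
\begin{equation}
\label{fisher}
\int_0^\infty\big(e^{-s}\|(f^s)'\|_1\big)^2ds=o(N).
\end{equation}
If $\psi$ has compact support and $m>0$, comparison with $f*\psi_s*G_{s+m}$ gives
$$\|f*\psi_s-f^{s+m}\|_1\le\|\psi-\psi*G_m\|_1+C_\psi\,e^{-s}\|(f^{s+m})'\|_1.$$
The first term is small for large $m$. For fixed $m$, the average of the second over $s\in[0,N]$ tends to $0$ by \eqref{fisher}. So for any two compactly supported densities $\psi$ and $\tilde\psi$,
$$\frac1N\int_0^N\|f*\psi_s-f*\tilde\psi_s\|_1\,ds\longrightarrow0.$$
In the coordinates $(x,s)\mapsto x+ie^{-s}$, the law of $z$ has density $N^{-1}(f*\psi_s)(x)\mathbf 1_{[0,N]}(s)$, where $\psi$ is the density of $u$. For $g=a+ib$, the law of $z\cdot g$ has the same form, with $\psi$ replaced by the density of $(u+a)/b$ and $[0,N]$ shifted by $-\log b$. The lemma follows.
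\end{proof}

\subsection{Passing to the limit}

Consider the countably many quantities $w_v(z\cdot g)$ and $\ell_\xi(J,z\cdot g)$, where $g$ has rational coordinates and the endpoints of $J$ are rational or infinite. Record which of them are infinite, and record the ratio, as a point of $[0,\infty]$, of any two finite ones attached to the same singular point. This record is a random point of a compact metrisable space.

After extracting a subsequence, the record converges in law. By Skorokhod's representation theorem we can define all the triples $(\theta_j,t_j,u_j)$ on one probability space in such a way that the record converges almost surely. Lemma \ref{folner} has the following consequence.

\vspace{2mm}
\noindent\textbf{Invariance principle.} \textit{The probability of an event defined by the limit of the record is unchanged when $z$ is replaced by $z\cdot g$, for rational $g$.}
\vspace{2mm}

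\noindent We write $a\lesssim b$ if $a/b$ is bounded for large $j$, by a constant which may depend on the sample. We write $a\asymp b$ if $a\lesssim b\lesssim a$. Quantities with no specified point of $\Hy$ are evaluated at $z$.

\begin{lemma}
\label{full}
Almost surely, each half-plane $\xi$ is of one of the following two types:
\begin{itemize}
\item empty: for every bounded $J$, $\ell_\xi(J)=\infty$ for large $j$;
\item full: for every bounded non-empty $J$, $\ell_\xi(J)$ is finite for large $j$, and $\ell_\xi(J)\asymp\ell_\xi$.
\end{itemize}
Moreover, at least one half-plane is full.
\end{lemma}

\begin{proof}
Let $\Theta_\xi$ be the set of slopes on $X$ of the saddle connections in $\xi$, and let $\tau=-\log\dist(\theta,\Theta_\xi)$. Let $H(s)$ be the infimum of the heights $|y|$, measured on $X$, of those whose slope is at distance less than $e^{-s}$ from $\theta$. The function $H$ is non-decreasing, it is infinite for $s>\tau$, and $H(0)\ge w_v(i)/3$.

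Put $\tau'=\min(N,\tau-1)$. For $0\le s\le\tau'$, the surface $X_{\gamma(s)}$ has a saddle connection in $\xi$ with slope in $[-\frac12,\frac12]$. Lemma \ref{trap} and \eqref{lip} then give
$$e^{-s}H(s)\le\ell_\xi((-1,1),\gamma(s))\le w_v(i)\,e^{CN}.$$
So $\log H$ increases by at most $CN$ on $[0,\tau']$. For fixed $m\geq1$ it follows that
$$\Ex\Big[\log\frac{H(t+m)}{H(t-m)}\ ;\ m\le t\le\tau'-m\Big]\le Cm.$$
Outside the event $\{m\le t\le\tau'-m\}$ we have $H(t-m)=\infty$, except with probability $O(m/N)$.

Given a rational $a>1$, take $e^m\ge a+1$. Then
$$\ell_\xi((-a,a))\ge e^{-t}H(t-m),\qquad\ell_\xi\le2e^{-t}H(t+m).$$
By Markov's inequality, almost surely either $\ell_\xi((-a,a))=\infty$ for large $j$, or $\ell_\xi\lesssim\ell_\xi((-a,a))<\infty$. By the invariance principle, the same alternative holds for every pair of nested concentric bounded intervals with rational endpoints. This is the dichotomy.

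Finally $\dist(\theta,E(X))\le e^{-t}$, so $X_z$ always has a saddle connection with slope in $(-3,3)$. Hence the half-planes are not all empty.
\end{proof}

\noindent We note a simple way of shortening a saddle connection, which will be used twice. Let $\xi$ be full and let $b\in(0,1)$ be rational. Take a saddle connection of $X_z$ in $\xi$ with slope in $(-1,1)$ and length at most $2\ell_\xi$. Its slope lies in $(a+b,a+2b)$ for some $a\in\frac b2\Z\cap[-3,3]$. On $X_{z\cdot(a+ib)}$ its slope lies in $(1,2)$, and its height has been multiplied by $b$. Thus there is a rational $a\in[-3,3]$ such that
\begin{equation}
\label{shorten}
\ell_\xi\big((1,2),z\cdot(a+ib)\big)\le5b\,\ell_\xi\qquad\text{for infinitely many }j.
\end{equation}

\section{Non-divergence}
\label{nondivergence}

We say that $v$ is \textit{thick} if $\ell_\xi\lesssim w_v$ for every half-plane $\xi$ at $v$. All these half-planes are then full. Like fullness, thickness is an event defined by the limit of the record, and it is unaffected by replacing $z$ with $z\cdot g$. The goal of this section is the following result. It plays the role which the non-divergence theorem of Kerckhoff, Masur and Smillie \cite{KMS} has for translation surfaces, in a setting where there is no invariant area.

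\begin{theorem}
\label{tight}
Almost surely every singular point is thick, and $\sup_jD(z_j)<\infty$.
\end{theorem}

\noindent In the geometric arguments below we fix a sample and freely pass to subsequences in $j$. This is harmless, since a bound on $\ell_\xi/w_v$ along a subsequence holds along the whole sequence. When several singular points appear in one developed picture, the lengths attached to them are converted to the scale of that picture.

\subsection{Turning around a singular point}

\begin{lemma}
\label{around}
If $\ell_\xi\lesssim w_v$ for one half-plane $\xi$ at $v$, then $v$ is thick.
\end{lemma}

\begin{proof}
It is enough to prove the same bound for a half-plane $\hat\xi$ adjacent to $\xi$. Normalise $w_v=1$, and say that $\xi$ is an upper half-plane. Let $\Delta$ be the maximal free disc through $v$ centred on the vertical ray of $\xi$. Its radius is at most $\ell_\xi\lesssim1$. It has another singular boundary point $b$, representing some $v'\in S$, and $|b|\ge1$. So $\im b\gtrsim1$, and the chord $[b,0]$ is a saddle connection of bounded slope and bounded length. The half-plane $\xi'$ at $v'$ which contains it is therefore full, with $\ell_{\xi'}\lesssim1$.

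Assume that $b$ and $\Delta$ converge. Choose a small fixed interval $J$ of slopes, close to the limit slope of the chord but at positive distance from it, such that the rays from $b$ with slopes in $J$ pass $0$ on the side of $\hat\xi$. These rays stay in $\Delta$ until they have entered $B_v(1/2\Lambda)$. They miss $v$, and they leave $B_v(1/2\Lambda)$ inside $\hat\xi$. From then on they stay in a sector of $\hat\xi$ with vertex $v$ and slopes in a bounded interval $\hat J$. They meet no singular point as long as this sector is free. Hence
$$\ell_{\hat\xi}(\hat J)\lesssim\ell_{\xi'}(J)+|b|\lesssim1.$$
By Lemma \ref{full}, $\hat\xi$ is full and $\ell_{\hat\xi}\lesssim1$.
\end{proof}

\noindent In particular, if $v$ is not thick, then $\ell_\xi(J)/w_v\to\infty$ for all $\xi$ at $v$ and all bounded $J$. The saddle connections at $v$ of length at most $Cw_v$ then become horizontal as $j\to\infty$. Their lengths are asymptotically unchanged by a bounded vertical stretch, so that
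\begin{equation}
\label{frozen}
\frac{w_v(\gamma(t-T))}{w_v(\gamma(t))}\longrightarrow1\qquad\text{for every fixed }T>0,\text{ if $v$ is not thick.}
\end{equation}

\subsection{Free quadrants}

The next lemma rules out a singular point which has a very short saddle connection, and also a free quadrant whose size is that of a full half-plane. By \eqref{frozen}, the ratio between these two lengths could only decrease along the flow. We show that it cannot do so with positive frequency.

\begin{lemma}
\label{quadrant}
Almost surely the following holds. If $\xi$ is a full half-plane at $v$ and $\ell_\xi(J)\gtrsim\ell_\xi$ for some unbounded interval $J$, then $v$ is thick.
\end{lemma}

\begin{proof}
We treat intervals which are unbounded to the right, the other case being symmetric. For $T>0$ with $e^T$ rational, let $\mathcal E_T$ be the event that $\xi$ is full, $v$ is not thick, and
$$\lim_j\ \frac{\ell_\xi((1,2),z)}{\ell_\xi((-1,\infty),z\cdot ie^T)}<\frac1{100}.$$

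\noindent\textit{Step 1: reduction to $\mathcal E_T$.} Suppose that the hypothesis of the lemma holds and that $v$ is not thick. As $\xi$ is full, $\ell_\xi((-4,\infty))\ge q\,\ell_\xi$ for large $j$, where $q>0$ depends on the sample. For $|a|\le3$ we get
$$\ell_\xi\big((-1,\infty),z\cdot(a+i)\big)\ge e^{-3}q\,\ell_\xi.$$
Apply \eqref{shorten} with $b=e^{-T}$ so small that $5b<e^{-3}q/100$. Since $(a+ib)\cdot ie^T=a+i$, the event $\mathcal E_T$ occurs at the point $z\cdot(a+ib)$. There are countably many pairs $(a,b)$. By the invariance principle, it suffices to prove that $\Pb(\mathcal E_T)=0$ for each $T$.

\vspace{2mm}
\noindent\textit{Step 2: a function along the flow.} Put
$$F(s)=\log\frac{\ell_\xi((0,\infty),\gamma(s))}{w_v(\gamma(s))}\ \ge0.$$
The numerator is an infimum over a family which does not depend on $s$, namely the saddle connections in $\xi$ whose slope on $X$ exceeds $\theta$. So $F$ is either identically infinite or the difference of two non-increasing $1$-Lipschitz functions. In the second case it is $1$-Lipschitz.

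Fix $\delta>0$. Let $\theta^+=\sup(\Theta_\xi\cap[-2,2])$, and let $\Omega_j$ be the event $\{\theta<\theta^+-e^{-\delta N}\}$. It depends only on $\theta$. On $\Omega_j$, Lemma \ref{trap} applied at $z^+=\theta^++ie^{-\delta N}$ gives
$$\ell_\xi((-1,1),z^+)\le w_v(z^+)e^{CD(z^+)}.$$
The saddle connections counted on the left have slopes exceeding $\theta$ on $X$. The point $z^+$ is within $\delta N+C$ of both $i$ and $\gamma(0)$. Therefore, for large $j$,
$$F(0)\le C\delta N\qquad\text{on }\Omega_j.$$
The probability that $|\theta-\theta^+|\le e^{-\delta N}$ is at most $2e^{-\delta N}/|A|$, which tends to $0$. If $\theta>\theta^++e^{-\delta N}$, then $\dist(\theta,\Theta_\xi)\geq e^{-\delta N}$, and $\ell_\xi((1,2))=\infty$ unless $t\le\delta N+1$. Hence
\begin{equation}
\label{omega}
\limsup_j\ \Pb(\mathcal E_T\setminus\Omega_j)\le\delta.
\end{equation}

\noindent\textit{Step 3: telescoping.} For $M>0$ let $F_M=\max(F,M)$. Let
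$$Z_j=F_M(t-T)-F_M(t)\quad\text{on }\Omega_j,\qquad Z_j=0\quad\text{elsewhere}.$$
Then $|Z_j|\le T$. Integrating first in $t$, and using $M\le F_M\le M+F$, we obtain
\begin{equation}
\label{telescope}
\limsup_j\ \Ex Z_j\le\limsup_j\ \frac{T(C\delta N+T)}N= CT\delta.
\end{equation}
We now bound $Z_j$ from below.
\begin{itemize}
\item If $v$ is not thick, then $\liminf Z_j\ge0$. Indeed the numerator in $F$ is non-increasing, and the denominator satisfies \eqref{frozen}.
\item If $v$ is thick, then $F(t)$ is bounded for large $j$, because $\ell_\xi((0,\infty),\gamma(t))\le2\ell_\xi((1,2))\lesssim w_v$. So $Z_j=0$ for large $j$, outside an event whose probability $p_M$ tends to $0$ as $M\to\infty$.
\item On $\mathcal E_T$, for large $j$,
$$\ell_\xi((0,\infty),\gamma(t-T))\ge\tfrac12\,\ell_\xi((-1,\infty),z\cdot ie^T)\ge50\,\ell_\xi((1,2))\ge25\,\ell_\xi((0,\infty),\gamma(t)).$$
As $v$ is not thick, this shows that $F(t-T)\to\infty$. With \eqref{frozen}, it gives $Z_j\ge\mathbf 1_{\Omega_j}$ for large $j$.
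\end{itemize}
Fatou's lemma, \eqref{omega} and \eqref{telescope} give $\Pb(\mathcal E_T)\le\delta+Tp_M+CT\delta$. Let $M\to\infty$, then $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{tight}}

Let $K$ be the set of points at distance at most $1$ from the segment $[-1,1]\subset\C$. We call \textit{stadium} an image of $K$ by a map $\zeta\mapsto R\zeta+b$, $R>0$, whose interior is free. This shape is convenient for two reasons. Lemma \ref{sweep} applies to it, and each boundary point of $K$ is the end of a horizontal unit segment contained in $K$.

\begin{lemma}
\label{stadium}
Let $v'$ be a singular point on the boundary of a stadium, normalised so that $R=1$. Let $\xi'$ be a half-plane at $v'$ which contains a point of the stadium at vertical distance $\gtrsim1$ from $v'$. If $\ell_{\xi'}(J)\lesssim1$ for some bounded $J$, then $v'$ is thick.
\end{lemma}

\begin{proof}
The half-plane $\xi'$ is full and $\ell_{\xi'}\lesssim1$. The given point and a horizontal unit segment issued from $v'$ span a triangle inside the stadium. Its interior is free, so $\ell_{\xi'}(J')\gtrsim1$ for some fixed unbounded interval $J'$. Lemma \ref{quadrant} applies.
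\end{proof}

\noindent\textit{Some singular point is thick.} Take a full half-plane $\xi$ at a point $v$, say an upper one. Apply Lemma \ref{sweep} in $\xi$ to the convex hull $K'$ of $0$ and $K+2i$. Its two radial sides end at $\pm\frac85+\frac65i$. Since $\xi$ is full, we get a smallest $R$ and a singular point $b$ on the boundary of $RK'$. By minimality of $R$, the point $b$ lies on the stadium $R(K+2i)$, it satisfies $\im b\ge\frac65R$, and $[0,b]$ is a saddle connection. This saddle connection has bounded slope and length at most $5R$, and the bottom of the stadium is at height $R$. Lemma \ref{stadium} applies to the lower half-plane at $b$.

\vspace{2mm}
\noindent\textit{All singular points are thick.} Suppose not. Each regular point $p$ is the centre of a maximal stadium, which has a finite non-empty set of singular boundary points. Let $S(p)\subset S$ be the image of this set, and let $S(v)=\{v\}$ for $v\in S$. For $p'$ close to $p$ we have $S(p')\subset S(p)$. Indeed, the maximal stadium varies continuously, its immersion extends across the regular boundary points, and a small cone neighbourhood contains only one singular point.

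So the set where $S(p)$ contains a thick point and the set where it contains a non-thick point are both closed. They are non-empty and cover the connected surface $X_z$, so they meet. Passing to a subsequence, we obtain a stadium, normalised to be $K$, with boundary points $b$ and $b'$ representing a thick point $v$ and a non-thick point $v'$. We may assume that $b$ and $b'$ converge.

If the limits have different heights, then $[b',b]$ is a saddle connection of bounded slope and length. Lemma \ref{stadium} shows that $v'$ is thick, a contradiction.

Otherwise, by symmetry, assume that the common limit height is at most $0$. Let $B\subset K$ be the disc of centre $i/2$ and radius $1/4$. Let $\xi$ and $\xi'$ be the upper half-planes at $b$ and $b'$ which contain $B$. The segment $[b,b']$ is a union of saddle connections, so $w_v\lesssim1$. As $v$ is thick, $\ell_\xi(J)\lesssim1$ for every $J$. There is thus a saddle connection of bounded length issued from $b$ and aimed at $B$. It cannot end inside the stadium, so it crosses $B$. The disc $B$ and the remaining part of this saddle connection lie in a sector of $\xi'$ with vertex $b'$, bounded slopes and bounded radius. This sector is not free, since the saddle connection ends in $S$. So $\ell_{\xi'}(J')\lesssim1$ for some bounded $J'$, and Lemma \ref{stadium} again gives a contradiction.

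\vspace{2mm}
\noindent\textit{The bound on $D$.} A free disc of radius $R$ through $v$ contains a sector at $v$ of radius $R$ and angle $2\pi/3$. This sector contains one whose slopes form an interval from a fixed finite list of bounded intervals. Since $v$ is thick, $W_v\lesssim w_v$. Together with Lemma \ref{polar}(1), this bounds $D$. \qed

\section{Dynamics of the Teichm\"uller flow}
\label{dynamics}

We now combine Proposition \ref{mean} with Theorem \ref{tight}. We first show that the lengths $w_v$ contract at a definite rate, and then deduce that there is no critical sequence of dissipative surfaces.

\subsection{Contraction}

We keep the setting of Section \ref{scales}.

\begin{lemma}
\label{drift}
For each $v$ there is $h_v>0$ such that, locally uniformly in $g\in\Hy$,
$$\Ex\log\frac{w_v(z\cdot g)}{w_v(z)}\longrightarrow h_v\log\im g.$$
\end{lemma}

\begin{proof}
The functions $g\mapsto\log(w_v(z\cdot g)/w_v(z))$ are $1$-Lipschitz, vanish at $i$, and converge almost surely at rational points. So they converge locally uniformly to a random function $L$, and their expectations converge to $\chi=\Ex L$. By Lemma \ref{folner}, $\chi(g\cdot g')=\chi(g)+\chi(g')$. A continuous homomorphism from the affine group to $\R$ has the form $h_v\log\im g$. Since $L(ib)\le0$ for $b<1$, we have $h_v\ge0$.

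Suppose that $h_v=0$. Then almost surely $L(ib)=0$ for all $b<1$. By the invariance principle, almost surely $L(a+ib)=L(a+i)\ge-3$ for all rational $a\in[-3,3]$ and $b\in(0,1)$. But $v$ is thick, so \eqref{shorten} gives, for each such $b$, an $a$ with
$$L(a+ib)\le\log(5b)+\lim_j\log(\ell_\xi/w_v).$$
This is a contradiction for small $b$.
\end{proof}

\subsection{Proof of the main theorem}

We prove the following uniform statement.

\begin{theorem}
\label{uniform}
Assume that some $\lambda_v$ differs from $1$. There is $\epsilon=\epsilon(k,\lambda)>0$ such that for all $X\in\MD$ and all $N\ge D(X)/\epsilon$,
$$\big|\{\theta\in[-1,1]\ :\ \dist(\theta,E(X))\le e^{-N}\}\big|\le e^{-\epsilon N}.$$
\end{theorem}

\begin{proof}
Otherwise, counterexamples for $\epsilon=1/j$ form a critical sequence. By Lemma \ref{drift} and the assumption, $h=\sum c_vh_v>0$. In the disc model $\im g$ is a Poisson kernel, so
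$$\int\log\im g\ d\sigma_T(g)=\log\big(1-\tanh^2(T/2)\big)\le2-T.$$
Let $\delta\in(0,1)$. By Theorem \ref{tight} there is $M\geq1$ such that $\Pb(D(z)>M)\le\delta$ for all $j$. By Lemma \ref{folner}, $\limsup_j\Pb(D(z\cdot g)>M)\le\delta$ for every $g$.

For $T\ge1$, integrate the inequality of Proposition \ref{mean} over the event $\{D(z)\le M\}$, and let $j\to\infty$. The left-hand side of that inequality is bounded by $CT$ in absolute value. So the lower limit of its integral is at least $h(T-2)-C\delta T$. On the event we have $D(z\cdot g)\le M+CT$ by \eqref{lip}. So the upper limit of the integral of the right-hand side is at most $CM+C\delta T$. We obtain
$$h(T-2)\le CM+C\delta T\qquad\text{for all }T\ge1.$$
This is false for large $T$ if we choose $\delta<h/2C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{uniform} to $X$ and to its rotation by $\pi/2$. The upper box dimension of $E(X)$ is at most $1-\epsilon$, and Proposition \ref{MS} concludes.
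\end{proof}

\subsection{Piecewise affine homeomorphisms of the circle}

The lower bounds come from classical Denjoy theory.

\begin{lemma}
\label{lower}
Let $(F_t)$ be a family of lifts of piecewise affine circle homeomorphisms, Lipschitz in $t$ for the uniform norm. Assume that the variation of $\log DF_t$ on the circle is at most $V$, and that the rotation numbers cover an interval of length $1$. Then the parameters with irrational rotation number form a set of Hausdorff dimension at least $c(V)>0$.
\end{lemma}

\begin{proof}
The irrational numbers whose partial quotients are at most $2$ form a set $\mathcal Q$ of positive Hausdorff dimension. Suppose that the rotation number $\alpha$ of $F_t$ belongs to $\mathcal Q$ modulo $1$. By Denjoy's theorem and inequality \cite[Chapter VI]{Herman1}, there is a lift $H$ of a homeomorphism with $H\circ F_t=H+\alpha$, and $|\log DF_t^q|\le V$ for each denominator $q$ of a convergent of $\alpha$. An integer $m\ge2$ is a sum of $O(\log m)$ such denominators, so $DF_t^m\le m^{CV}$ with $C$ absolute.

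Let $I$ be an interval with $|H(I)|=s\le\frac12$. Since $\alpha$ has bounded type, the first $C/s$ iterates of $I$ cover the circle. Thus $1\le(C/s)^{1+CV}|I|$, and $H$ is uniformly H\"older with exponent $\beta=1/(1+CV)$. It follows that $|H\circ F_{t'}-H-\alpha|=O(|t-t'|^\beta)$, so the rotation number of $F_{t'}$ is $\alpha+O(|t-t'|^\beta)$. The rotation number is therefore $\beta$-H\"older on the preimage of $\mathcal Q$, and this preimage has dimension at least $\beta\dim_H\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
Let $X_f$ be the cylinder $\R/\Z\times[0,1]$ with $(x,1)$ glued to $(f(x),0)$. It is a triangulable dilation torus. Its singular points correspond to the break points of $f$, and their factors are, up to inversion, the ratios of the one-sided derivatives. As $f$ is not a rotation, $X_f$ is dissipative. The first return map to $\R/\Z\times\{0\}$ in the direction of slope $\theta$ is $x\mapsto f(x-\theta)$, which is conjugate by a rotation to $f-\theta$. So (1) follows from Theorem \ref{main}, and (2) from Lemma \ref{lower}.
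\end{proof}

\noindent The same construction proves (1) for every orientation-preserving affine interval exchange transformation of the circle whose suspension is dissipative.

\subsection{Dimension in the moduli space}

\begin{proof}[Proof of Theorem \ref{moduli}]
Let $\mathcal N=\{X:0\in E(X)\}$. By Proposition \ref{MS}, it contains all the surfaces whose vertical foliation is not Morse-Smale. Work in a small relatively compact flow box, in an orbifold chart, for the locally free flow $X\mapsto X_{\theta+i}$. The function $D$ is bounded there. By Lemma \ref{stable}, the $\delta$-neighbourhood of $\mathcal N$ lies in $\{X:\dist(0,E(X))\le L\delta\}$ for some $L$. We have $E(X_{\theta+i})=E(X)-\theta$. By Theorem \ref{uniform} and Fubini's theorem, this neighbourhood has volume $O(\delta^\epsilon)$. Since $\epsilon$ does not depend on the box, $\dim_H\mathcal N\le d-\epsilon$.

In genus one, all $k_v$ equal $1$. Since $\prod\lambda_v=1$, the space $\MD$ contains a suspension $X_f$, possibly with marked points. For $X$ close to $X_f$, transport the circle $y=\frac12$ to $X$ by the map which is affine on triangles. We get a closed polygonal curve which is a global transversal for all slopes in $[-1,2]$. In the arclength parameter, the first return maps satisfy the assumptions of Lemma \ref{lower} with a uniform $V$. So for each such $X$, the set of $\theta\in[-1,2]$ for which $X_{\theta+i}$ has a minimal vertical foliation has dimension at least $c(V)$.

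Let $X$ range over a $(d-1)$-dimensional transversal to the flow. The map $(X,\theta)\mapsto X_{\theta+i}$ is a local diffeomorphism. By Marstrand's inequality \cite[Chapter 7]{Falconer}, a set whose fibres over an open subset of $\R^{d-1}$ all have dimension at least $c$ has dimension at least $d-1+c$. This gives the lower bound.
\end{proof}

\subsection{Arbitrary dilation factors}

Dissipativity entered only through the inequality $h>0$. For all surfaces, Theorem \ref{tight} gives the following analogue of Masur's bound \cite{Masur} on divergent directions.

\begin{theorem}
\label{recurrence}
For any $(k,\lambda)$ there are $\epsilon>0$ and $M$ with the following property. For every $X\in\MD$, the slopes $\theta\in\R$ which are not Morse-Smale and satisfy $\liminf_{t\to\infty}D(\theta+ie^{-t})>M$ form a set of Hausdorff dimension at most $1-\epsilon$.
\end{theorem}

\begin{proof}
Suppose not. By countable stability of the Hausdorff dimension, and after a shear, there are $X_j$ and $t_j\geq0$ such that the set
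$$\{\theta\in E(X_j)\cap[-1,1]\ :\ D(\theta+ie^{-t})>j\ \text{ for all }t\ge t_j\}$$
has dimension greater than $1-1/j$. Choose $N_j\ge j(t_j+D(X_j))$ such that the $e^{-N_j}$-neighbourhood $A_j$ of this set in $[-1,1]$ has measure at least $e^{-N_j/j}$. This is a critical sequence. By \eqref{lip}, $D(z_j)\ge j-C$ with probability at least $1-1/j$, which contradicts Theorem \ref{tight}.
\end{proof}

\section{Further comments/open questions}

\paragraph*{\bf Trivial dilation factors}
When all $\lambda_v$ equal $1$, the left-hand side in Proposition \ref{mean} vanishes. This is unavoidable, since translation surfaces have no Morse-Smale direction. Our argument does not distinguish translation surfaces from the other surfaces of this kind, which include all those with a single singular point.

\begin{question}
Does $E(X)$ have dimension less than $1$ as soon as the linear holonomy of $X$ is non-trivial?
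\end{question}

\paragraph*{\bf The value of the dimension}
The proof proceeds by contradiction and gives no value for $\epsilon$. For a geometrically finite Kleinian group, the Hausdorff and box dimensions of the limit set agree, and they equal a critical exponent.

\begin{question}
Do the Hausdorff and box dimensions of $E(X)$ agree? Is their value the same for almost every surface in a connected component of $\MD$?
\end{question}

\paragraph*{\bf Non-linear maps}
The affine structure is used throughout, both to develop convex sets and to define the class of Section \ref{energy}.

\begin{question}
Does Theorem \ref{circle} hold for every piecewise smooth circle homeomorphism which has a break point and whose derivative is bounded away from zero?
\end{question}

\end{document}
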